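\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Murnaghan-type limits and the three-leg vertex]{Murnaghan-Type Limits and the Three-Leg Pandharipande--Thomas Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B37; 14N35; 05E10}

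\begin{abstract}
For every triple $\lambda$ of Young diagrams we construct a simple module $\widetilde W_\lambda$ over the shifted affine Yangian of $\mathfrak{gl}_1$ whose character is the Pandharipande--Thomas vertex with legs $\lambda$. This proves a conjecture of Gaiotto and Rap\v{c}\'ak. The weight spaces of $\widetilde W_\lambda$ are the cohomology rings of the loci of stable pairs fixed by the Calabi--Yau torus. We show that these loci are towers of $\PP^1$-bundles, so they are nonsingular, as Pandharipande and Thomas conjectured. The module is a limit of finite-dimensional modules, and its generators obey a Pieri rule which merges and splits the loops of double dimer configurations.
\end{abstract}

\maketitle

\section{Introduction}

The topological vertex is a power series attached to a triple $\lambda=(\lambda^1,\lambda^2,\lambda^3)$ of Young diagrams. Curve counts on toric Calabi--Yau threefolds are assembled from it. In Donaldson--Thomas theory it counts plane partitions with three infinite legs. Pandharipande and Thomas \cite{PT} found a second form of the vertex, which counts torus-fixed stable pairs on $\C^3$. With at most two legs these pairs are isolated. With three legs they move in products of projective lines, and a box configuration is counted with a power of $2$. Jenne, Webb and Young \cite{JWY} proved that the two counts differ by MacMahon's function.

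Plane partitions with legs index weight bases of modules over the quantum toroidal algebra of $\mathfrak{gl}_1$, or elliptic Hall algebra \cite{FJMM}, and over its additive version, the affine Yangian \cite{Pr,Ts}. Gaiotto and Rap\v{c}\'ak \cite{GR} conjectured that Pandharipande--Thomas box configurations play the same role for lowest weight modules over the once shifted affine Yangian $Y_1$, and they tested this in examples. The difficult case is that of three nonempty legs. There the weights have multiplicities, the Cartan series $\psi(z)$ has Jordan blocks, and the poles of its eigenvalues no longer tell which boxes may be added.

Here we prove the conjecture for all $\lambda$. Fix nonzero complex parameters with $h_1+h_2+h_3=0$ and $h_1/h_2\notin\mathbb{Q}$, and put
\[
\Gamma=\Z h_1+\Z h_2,\qquad \varphi(z)=\prod_{i=1}^3\frac{z+h_i}{z-h_i}.
\]
We identify $\Gamma$ with the character group of the Calabi--Yau torus $T_0=\{t_1t_2t_3=1\}\subset(\C^*)^3$. Let $I\subset\C[X_1,X_2,X_3]$ be the ideal of the Cohen--Macaulay monomial curve with legs $\lambda$. Define integers $\kappa_w$ and a rational function $\psi_\lambda$ of degree one by
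\begin{equation}\label{eq:lowest}
\prod_{i=1}^3(1-X_i)\sum_{X^w\in I}X^w=\sum_w\kappa_wX^w,\qquad
\psi_\lambda(z)=\prod_w(z+w\cdot h)^{\kappa_w}.
\end{equation}
The $T_0$-fixed stable pairs with legs $\lambda$ form projective schemes $Q_\gamma$, where $\gamma\colon\Gamma\to\Z_{\ge0}$ records the weights of the cokernel (see Definition~\ref{def:Q}). We write $|\gamma|=\sum_v\gamma(v)$ and take cohomology with complex coefficients. Our main result is the following (see Theorems~\ref{thm:limit} and~\ref{thm:simple}).

\begin{Theorem}\label{thm:A}
The simple $Y_1$-module of lowest weight $\psi_\lambda$ has the form
\[
\widetilde W_\lambda\cong\bigoplus_\gamma H^*(Q_\gamma).
\]
The summand $H^*(Q_\gamma)$ is the generalized eigenspace of $\psi(z)$ with eigenvalue
$\psi_\lambda(z)\prod_v\varphi(z-v)^{\gamma(v)}$. The image of the Cartan subalgebra in its endomorphisms is the ring $H^*(Q_\gamma)$, acting by multiplication. In particular, the graded dimension of $\widetilde W_\lambda$ is the Pandharipande--Thomas box count.
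\end{Theorem}

The presentation of $\widetilde W_\lambda$ as a limit is modeled on Bechtloff Weising's Murnaghan-type representations of the positive elliptic Hall algebra \cite{BW}. Those modules have bases indexed by labelings of an infinite diagram. They are built as inverse limits along a growing chain of finite diagrams. The connecting maps keep or kill each weight vector, and they intertwine the operators once the contribution of the frozen boxes is removed. A nonvanishing property of the Pieri rule then shows that the limit is cyclic. Our construction has similar steps, with a growing hexagon in $\Gamma$ in place of a growing first row, although we use no theorem of \cite{BW}. Since our weights are not multiplicity free, we first need to understand the schemes $Q_\gamma$ (see Theorem~\ref{thm:tower}).

\begin{Theorem}\label{thm:B}
Every nonempty $Q_\gamma$ is a tower of $\PP^1$-bundles over a point. In particular it is connected and nonsingular. Its dimension is the number of loops in a double dimer configuration $m_\gamma$.
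\end{Theorem}

Nonsingularity of the $T_0$-fixed loci was conjectured by Pandharipande and Thomas \cite[Conjecture~2]{PT}. The same loops govern the action of the generators (see Proposition~\ref{prop:pieri} and Corollary~\ref{cor:pieri}).

\begin{Theorem}\label{thm:C}
If $Q_\gamma\ne\varnothing$, the ring $H^*(Q_\gamma)$ is a tensor product of copies of $\C[x]/(x^2)$, one for each loop of $m_\gamma$. Up to explicit invertible factors, the components of the generators $e_0,f_0\in Y_1$ are the Frobenius algebra maps which create, delete, merge and split loops.
\end{Theorem}

Several ingredients have appeared before. The relation of the three-leg vertex to double dimers, with the tripartite boundary conditions of \cite{KW}, is due to Jenne, Webb and Young \cite{JWY}. Related rank two box counts occur in \cite{GKY}. Towers of lattices indexed by planar curves are familiar from geometric Satake theory \cite{CK,FKK}, and the maps in Theorem~\ref{thm:C} are those of Khovanov \cite{Kh}. Proposition~\ref{prop:generic} is a version of the plane partition formulas of \cite{FJMM,Pr}. Shifted Yangians are known to act on critical cohomology in great generality \cite{COZZ,RSYZ}, and simple modules of quantum loop algebras have a description by shuffle algebras \cite{Ne}. For recent work on related vertices see \cite{DKK,JKNNZ,KN}. To our knowledge, these works give neither the weight multiplicities of the simple module nor the nonsingularity of $Q_\gamma$ when all three legs are present.

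The paper is organized as follows. Section~\ref{sec:defs} fixes notation and introduces the double dimer model. Section~\ref{sec:loci} proves Theorem~\ref{thm:B}. In Section~\ref{sec:modules} we construct the finite-dimensional modules $W^{(n)}$, their connecting maps and the limit $\widetilde W_\lambda$. In Section~\ref{sec:pieri} we prove a nonvanishing property of the Pieri rule and deduce that $\widetilde W_\lambda$ is simple.

\section{Definitions and notations}\label{sec:defs}

Throughout, ``almost all'' means ``all but finitely many''.

\subsection{Shifted affine Yangians}

\begin{Definition}
For $r\ge0$, let $\widetilde Y_r$ be the $\C$-algebra generated by $e_j,f_j$ $(j\ge0)$ and by the mutually commuting coefficients of a series $\psi(z)=z^r+\psi_0z^{r-1}+\psi_1z^{r-2}+\cdots$, with the following relations. For a polynomial $g(u)=\sum g_ju^j$ write $e(g)=\sum g_je_j$ and $f(g)=\sum g_jf_j$. Then
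\begin{gather}
\psi(z)e(g)=e\bigl(g(u)\varphi(z-u)\bigr)\psi(z),\qquad
\psi(z)f(g)=f\bigl(g(u)\varphi(z-u)^{-1}\bigr)\psi(z),\label{eq:R1}\\
[e(g),f(g')]=\frac{1}{h_1h_2h_3}\,[z^{-1}]\,g(z)g'(z)\psi(z),\label{eq:R2}
\end{gather}
where $g,g'$ are arbitrary polynomials and $\varphi(z-u)$ is expanded in $\C[u][[z^{-1}]]$. The \emph{shifted affine Yangian} $Y_r$ is the quotient of $\widetilde Y_r$ by the quadratic and cubic Serre relations of \cite[Section~1]{Ts} among the $e_j$ and among the $f_j$. The coefficients of $\psi(z)$ generate the \emph{Cartan subalgebra}.
\end{Definition}

A \emph{lowest weight module} is a module generated by a nonzero eigenvector of $\psi(z)$ which all $f_j$ kill. The eigenvalue is its \emph{lowest weight}. The next lemma spares us from checking the Serre relations.

\begin{Lemma}\label{lem:yangian}
\textup{(a)} For every polynomial $g'$ there is a Cartan element $p(g')$ such that $[p(g'),e(g)]=e(gg')$ and $[p(g'),f(g)]=-f(gg')$ for all $g$.

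\textup{(b)} A simple lowest weight $\widetilde Y_r$-module is determined by its lowest weight, and it is a $Y_r$-module.
\end{Lemma}

\begin{proof}
Taking logarithms in \eqref{eq:R1} gives
$[\log(z^{-r}\psi(z)),e(g)]=e(g(u)\log\varphi(z-u))$, and the same formula with a minus sign for $f$. We have $\log\varphi(z)=2h_1h_2h_3z^{-3}+\cdots$, so the coefficient of $z^{-3-j}$ in $\log\varphi(z-u)$ has degree exactly $j$ in $u$. This proves (a).

The universal module with a given lowest weight is spanned by words in the $e_j$ applied to the generator. The element $p(1)$ grades it by word length, so it has a unique simple quotient. The algebra $Y_0$ has a triangular decomposition whose middle factor is the polynomial ring in the $\psi_j$ \cite[Section~1]{Ts}. Hence it has lowest weight modules of every lowest weight. So does $Y_r$, by pulling back along $e_j\mapsto e_j$, $f_j\mapsto f_{j+r}$, $\psi(z)\mapsto z^r\psi(z)$. Uniqueness now gives (b).
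\end{proof}

\subsection{Stable pairs with three legs}

Let $S=\C[X_1,X_2,X_3]$, let $K$ be the ring of Laurent polynomials in the $X_i$, and set $t=X_1X_2X_3$. Write $\be_i$ for the standard basis of $\Z^3$ and $\one=(1,1,1)$. We grade $K$ by $\Gamma$, with $\deg X^w=w\cdot h$. The $w\in\Z^3$ with $w\cdot h=v$ are the \emph{lifts} of $v$. They form a coset of $\Z\one$.

Regard Young diagrams as subsets of $\Z_{\ge0}^2$. For a cyclic permutation $(i,j,k)$ of $(1,2,3)$, let $I_i$ be the ideal of $S_i=S[X_i^{-1}]$ spanned by its monomials $X^w$ with $(w_j,w_k)\notin\lambda^i$. Then $I=I_1\cap I_2\cap I_3$. Put
\[
M=\bigl(S_1/I_1\oplus S_2/I_2\oplus S_3/I_3\bigr)\big/S\cdot\one .
\]
Each $\Gamma$-graded component of $M$ is finite-dimensional. So is the subspace killed by any given power of $(X_1,X_2,X_3)$.

\begin{Definition}\label{def:Q}
For finitely supported $\gamma\colon\Gamma\to\Z$, let $Q_\gamma$ be the scheme of $\Gamma$-graded $S$-submodules of $M$ whose component of degree $-v$ has dimension $\gamma(v)$ for all $v$. It is a closed subscheme of a product of Grassmannians, and is empty if $\gamma$ takes a negative value.
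\end{Definition}

For each value of $|\gamma|$, only finitely many $Q_\gamma$ are nonempty.

\begin{Remark}
Stable pairs $S\to F$ supported on the curve $I$, with cokernel at the origin, correspond to finite-dimensional submodules of $M$ \cite[Section~2]{PT}. The $Q_\gamma$ are the $T_0$-fixed loci with their natural scheme structure. Indeed, a $T_0$-fixed family with legs $\lambda$ is constant away from the origin, because the torus $\{(s,s^{-1})\}$ has isolated reduced fixed points on the Hilbert schemes of points of $\C^2$. Restriction away from the origin then maps $F$ to $\bigoplus S_i/I_i$. By purity this map is injective on every fiber, so its cokernel is flat.
\end{Remark}

It is convenient to dualize. Let $A_i=\{w\in\Z^3\mid X^{-w}\notin I_i\}$. This set is stable under adding any $\be_j$ and under subtracting $\be_i$. It contains all $w$ with $w_j>0$ for some $j\ne i$, and it meets each coset of $\Z\one$ in a half-line. Let $E\subset\C^3$ be the plane of vectors with sum zero, let $E_i\subset E$ be the line on which the $i$-th coordinate vanishes, and put
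\[
\cA=\{(F_1,F_2,F_3)\in E\otimes K\mid \text{all exponents of $F_i$ lie in $A_i$}\}.
\]
This is a $\Z^3$-graded $S$-module. Its component of weight $w$ is $E$ if $w$ lies in all three $A_i$. It is $E_i$ if $w$ lies in all but $A_i$, and zero otherwise. For $v\in\Gamma$, the component $\cA_v$ is free of rank two over $\C[t]$.

\begin{Lemma}\label{lem:dual}
\textup{(a)} $Q_\gamma$ is the scheme of $\Gamma$-graded submodules $N\subset\cA$ with $\dim\cA_v/N_v=\gamma(v)$ for all $v$.

\textup{(b)} A $\Gamma$-graded submodule $N\subset E\otimes K$ with $N_v=\cA_v$ for almost all $v$ is contained in $\cA$. This remains true after extending scalars to any commutative $\C$-algebra.
\end{Lemma}

\begin{proof}
Under the constant term pairing, $\cA$ is the $\Z^3$-graded dual of
$M'=K^3/(\bigoplus I_i+K\one)$. Since $S_1\cap S_2\cap S_3=S$, the module $M$ embeds in $M'$, with quotient $K^3/(\bigoplus S_i+K\one)$. This quotient vanishes in weights $w\ge0$. For any other $w$, there is an $i$ such that multiplication by powers of $X_i$ does not change which $S_j$ contain $X^w$. These powers act injectively in weight $w$. Thus every element of $M'$ killed by powers of all the $X_i$ lies in $M$. The $X_i$ act nilpotently on any $\Gamma$-graded module with finitely many nonzero components. Taking annihilators therefore gives (a), also in families.

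For (b), let $(F_1,F_2,F_3)\in N_v$. Its product with $X_i^d$ lies in $\cA$ for large $d$. As $A_i$ is stable under subtracting $\be_i$, the exponents of $F_i$ lie in $A_i$.
\end{proof}

\subsection{Double dimers}

Draw $\Gamma$ in the plane as the triangular lattice, with an edge $v\to v+h_i$ of \emph{direction} $i$ for all $v$ and $i$. Each triangle is an oriented cycle. Incoming and outgoing edges alternate around each vertex.

\begin{Definition}
A \emph{$d$-cover} is a function $m$ from edges to $\Z_{\ge0}$ with sum $d$ on every triangle. An edge $a$ is \emph{single} for a $2$-cover $m$ if $m(a)=1$. Each triangle has zero or two single edges, so in the dual honeycomb graph the single edges form disjoint curves, called \emph{strands}. A strand is either a \emph{loop} or infinite in both directions. The \emph{regions} are the connected components of $\Gamma$ after the single edges are deleted.
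\end{Definition}

Each strand separates the plane and has one region along each side. A finite region has an outer boundary loop, and the region just outside that loop is its \emph{parent}. This matches finite regions with loops.

For an edge $a\colon v\to v'=v+h_i$ we have $t\cA_{v'}\subset X_i\cA_v\subset\cA_{v'}$. Define
\[
m_0(a)=\dim\cA_{v'}/X_i\cA_v,\qquad m_\gamma(a)=m_0(a)+\gamma(v)-\gamma(v').
\]
Then $m_0$ is a $2$-cover, since going around a triangle is multiplication by $t$. We call a finitely supported $\gamma$ \emph{valid} if $m_\gamma\ge0$, in which case $m_\gamma$ is a $2$-cover. Let $\deg_\gamma(v)$ be the sum of $m_\gamma$ over the six edges at $v$.

\begin{Lemma}\label{lem:weights}
We have
\[
\prod_v(z-v)^{4-\deg_\gamma(v)}=\psi_\lambda(z)\prod_v\varphi(z-v)^{\gamma(v)},
\]
and this function determines $\gamma$.
\end{Lemma}

\begin{proof}
Let $d(w)$ be the dimension of $\cA$ in weight $w$. The coefficient of $X^w$ in $\prod(1-X_i)\sum d(w)X^w$ is
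\[
d(w)-d(w-\one)+\sum_i\bigl(d(w-\one+\be_i)-d(w-\be_i)\bigr).
\]
Its sum over the lifts of $v$ is $2+(\deg_0(v)-6)$. On the other hand, $d$ is the sum of the indicator functions of $A_1$, $A_2$, $A_3$ and $\{w\mid X^{-w}\in I\}$, minus the constant $1$. The factor $\prod(1-X_i)$ kills all these terms but the fourth, which gives $-t\sum\kappa_wX^{-w}$. This proves the formula for $\gamma=0$. In general
\begin{equation}\label{eq:difference}
\deg_\gamma(v)-\deg_0(v)=\sum_i\bigl(\gamma(v-h_i)-\gamma(v+h_i)\bigr),
\end{equation}
which accounts for the factors $\varphi$. The right side is the product of $\gamma$ with a nonzero element of the domain $\C[\Gamma]$, so it determines $\gamma$.
\end{proof}

A \emph{lattice} of degree $v$ is a free $\C[t]$-submodule of $(E\otimes K)_v$ which spans it over $\C[t^{\pm1}]$. Two lattices have the same \emph{class} if they differ by a Laurent monomial. Two classes are \emph{adjacent} if they have representatives $L'\subset L$ of colength one. The neighbors of the class of $L$ correspond to the lines in $L/tL$, and the resulting graph is a tree \cite[Chapter~II, \S1]{Se}.

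We say that $\cA_v$ has class $(i,d)$ if $d$ lifts of $v$ carry the line $E_i$ and the others carry $0$ or $E$. These classes form three rays in the tree, with common origin $(1,0)=(2,0)=(3,0)$. The class of $\cA_v$ is constant on each region of $m_0$, and it moves to an adjacent class across each strand. A strand has \emph{type} $(i,d)$ if the classes on its sides are $(i,d-1)$ and $(i,d)$.

\begin{Lemma}\label{lem:ground}
The cover $m_0$ has exactly one strand of each type $(i,d)$, $d\ge1$, and it has no loops.
\end{Lemma}

\begin{proof}
Take $i=1$. Let $n_{jk}(v)$ be the number of lifts of $v$ in $A_k\setminus A_j$. At most one of $n_{jk}(v)$, $n_{kj}(v)$ is nonzero. Along a ray in direction $h_j$, the function $n_{jk}$ weakly increases to infinity. Along a ray in direction $h_k$, it weakly decreases to zero.

The vertices of class $(1,d')$ with $d'\ge d$ form the set $\Sigma=\{n_{12}\ge d\}\cap\{n_{13}\ge d\}$. It is stable under adding $h_1$, and every finite path has a translate by a positive multiple of $h_1$ inside it. So $\Sigma$ is connected and infinite. In the same way $\{n_{12}<d\}$ and $\{n_{13}<d\}$ are connected and infinite. Both contain $-nh_1$ for large $n$, because a lift $(s-n,s,s)$ in $A_2$ or $A_3$ must have $s>0$, and then it lies in $A_1$. Hence the complement of $\Sigma$ is connected and infinite.

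The edges between $\Sigma$ and its complement make up the strands of type $(1,d)$. Any one of these strands has all of $\Sigma$ on one side and all of the complement on the other. It is therefore the only one, and it is not a loop.
\end{proof}

For valid $\gamma$, each loop of $m_\gamma$ thus contains an edge where $m_\gamma\ne m_0$. So the number $\ell(\gamma)$ of loops is finite.

\section{Fixed loci from double dimers}\label{sec:loci}

\subsection{The schemes $Q_\gamma$}

\begin{Definition}
A valid $\gamma$ is \emph{admissible} if, in each infinite region of $m_\gamma$, the lattices $\cA_v$ have the same class for almost all $v$. We call this the class of the region.
\end{Definition}

\begin{Theorem}\label{thm:tower}
The scheme $Q_\gamma$ is nonempty if and only if $\gamma$ is admissible. In that case it is a tower of $\ell(\gamma)$ $\PP^1$-bundles over a point.
\end{Theorem}

\begin{proof}
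We use Lemma~\ref{lem:dual}(a). Let $N$ be a point of $Q_\gamma$ with values in a nonzero $\C$-algebra $R$, and extend scalars in $\cA$ to $R$. For an edge $a\colon v\to v'$ of direction $i$, put $C_a=N_{v'}/X_iN_v$. It is the kernel of the surjection $\cA_{v'}/X_iN_v\to\cA_{v'}/N_{v'}$ of locally free $R$-modules, so it is locally free of rank $m_\gamma(a)$. Thus $\gamma$ is valid. The three modules $C_a$ around a triangle through $v'$ are the subquotients of a filtration of $N_{v'}/tN_{v'}$, which is therefore locally free of rank two. We obtain
\begin{equation}\label{eq:edge}
\begin{cases}
X_iN_v=N_{v'}&\text{if }m_\gamma(a)=0,\\
X_iN_v/tN_{v'}\text{ is a line subbundle of }N_{v'}/tN_{v'}&\text{if }m_\gamma(a)=1,\\
X_iN_v=tN_{v'}&\text{if }m_\gamma(a)=2.
\end{cases}
\end{equation}
Within a region the $N_v$ therefore differ by monomials that do not depend on $N$. In an infinite region $N_v=\cA_v$ for almost all $v$. So $\gamma$ is admissible, and $N$ is uniquely determined on the infinite regions. On a finite region, $N$ is determined by its values on the parent and by a line subbundle of $N_u/tN_u$, where $u$ is a fixed vertex of the parent.

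Conversely, let $\gamma$ be admissible. A strand between two infinite regions is infinite, and almost all its edges are single for $m_0$. So these two regions have adjacent classes. Now choose arbitrary line subbundles for the finite regions, treating parents first. This gives a family of lattices, up to monomials, for every region, with adjacency across every strand.

Start from $N_v=\cA_v$ at a sufficiently distant vertex. The rules \eqref{eq:edge} select a lattice in the prescribed class at each successive vertex of any path. By the definition of $m_\gamma$, the lattice selected at $v$ has relative index $\gamma(v)$ with respect to $\cA_v$. A class contains at most one lattice of given degree and index. So the result is independent of the path, and $N_v=\cA_v$ for almost all $v$. By \eqref{eq:edge}, $N$ is an $S$-module, and $N\subset\cA$ by Lemma~\ref{lem:dual}(b). Each $N_v$ arises from a constant lattice by modifications along subbundles, so $\cA_v/N_v$ is locally free. Hence $N\in Q_\gamma(R)$.

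The two constructions are mutually inverse and natural in $R$. Each finite region contributes one $\PP^1$-bundle.
\end{proof}

For a single edge $a$ of $m_\gamma$, put $x_a=c_1(C_a)\in H^2(Q_\gamma)$.

\begin{Corollary}\label{cor:cohomology}
Let $\gamma$ be admissible. The classes $x_a$ alternate in sign along each strand and vanish on infinite strands. If $x_1,\dots,x_{\ell(\gamma)}$ are the classes of one edge from each loop, then
\[
H^*(Q_\gamma)=\C[x_1,\dots,x_{\ell(\gamma)}]/(x_1^2,\dots,x_{\ell(\gamma)}^2).
\]
Every finite region is contained in $\supp\gamma$.
\end{Corollary}

\begin{proof}
In K-theory $[N_u/tN_u]=[\cA_u/t\cA_u]+[t\cA_u/tN_u]-[\cA_u/N_u]$, so $N_u/tN_u$ has trivial Chern classes. Hence the two single edges of a triangle have opposite classes, and the projective bundle formula gives the presentation. Along an infinite strand the lattices on both sides are constant. On a finite region $N_v$ is not constant, so $\gamma(v)\ne0$.
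\end{proof}

\subsection{Adding one box}

Suppose that $\gamma$ and $\gamma'=\gamma+\delta_v$ are both valid, where $\delta_v$ is the indicator function of $v$. Let $a_i$ and $b_i$ be the incoming and outgoing edges of direction $i$ at $v$. In the honeycomb they bound a hexagon. Passing to $\gamma'$ lowers the cover by one on each $a_i$ and raises it by one on each $b_i$, so it exchanges the single and non-single sides of the hexagon. Let $o_\gamma$ be the indicator function of the single edges of $m_\gamma$. Then
\begin{equation}\label{eq:k}
m_\gamma(a_i)=2-o_\gamma(a_i),\quad m_\gamma(b_i)=o_\gamma(b_i);\qquad\text{put }k=\sum_i\bigl(o_\gamma(a_i)-o_\gamma(b_i)\bigr).
\end{equation}
If $b_i$ is single, so are the two sides next to it. Thus $k=0$ when no side or every side is single, and then the move creates or deletes a hexagonal loop. Otherwise $k$ is the number of maximal arcs of single sides.

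Call a strand \emph{active} if it contains a side of the hexagon. Let $\alpha$ and $\alpha'$ be the numbers of active loops of $m_\gamma$ and $m_{\gamma'}$. Counting ends shows that both covers have the same number $\beta$ of active infinite strands. Put $s=\alpha+\beta$ and $s'=\alpha'+\beta$.

\begin{Lemma}\label{lem:move}
\textup{(a)} If $k\ge1$ and $\beta\le1$, then $s+s'=k+1$.

\textup{(b)} If $\beta\ge2$, then $\alpha+\alpha'\le k-2$.

\textup{(c)} If $\beta\le1$, then $\gamma$ is admissible if and only if $\gamma'$ is.
\end{Lemma}

\begin{proof}
Let $k\ge1$. For each active strand of $m_\gamma$, take the closed side which does not contain $v$. These $s$ sets are disjoint. Let $Z$ be their union with the hexagon. The boundary of $Z$ consists of the active strands of $m_{\gamma'}$.

If $\beta\le1$, add a point at infinity. Then $Z$ is a connected surface in the sphere, glued from $s+1$ discs along $k$ arcs. Its Euler characteristic is $s+1-k=2-s'$, which proves (a).

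If $\beta\ge2$, then $v$ lies outside all active loops, so the pieces are discs and half-planes. Thus $Z$ is connected and unbounded, with first Betti number $k-s$. Each active loop of $m_{\gamma'}$ bounds a hole of $Z$. So $\alpha'\le k-s$, which proves (b).

For (c), the move joins $v$ with the regions across the active strands of $m_\gamma$. When $\beta\le1$, at most one of these regions is infinite. The same holds for the reverse move. So the infinite regions of $m_\gamma$ and $m_{\gamma'}$ agree up to finite sets.
\end{proof}

\section{Yangian modules from triples of Young diagrams}\label{sec:modules}

The natural formulas for the action contain products over all of $\Gamma$, in which infinitely many factors may be nontrivial. We therefore work in a finite window first. Let $\Omega_n\subset\Gamma$ be the set of vertices at distance at most $n$ from $0$. We always take $n$ so large that $\Omega_n$ contains the zeros and poles of $\psi_\lambda$.

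\subsection{A module on pairs of dimer covers}

Let $U\subset\Z^3$ be stable under adding each $\be_i$ and meet every coset of $\Z\one$ in a half-line. It defines a $1$-cover, whose value on $v\to v+h_i$ is the number of lifts $w$ of $v$ with $w\notin U$ and $w+\be_i\in U$. Let $D^0_+$ and $D^0_-$ be the $1$-covers defined by the sets of weights where $\cA$ has dimension at least $1$ and at least $2$. Then $m_0=D^0_++D^0_-$.

\begin{Definition}
A \emph{state} of weight $\gamma$ is a pair $D=(D_+,D_-)$ of $1$-covers such that $D_++D_-=m_\gamma$ and $D_\pm=D^0_\pm$ on almost all edges. We call $c=\pm1$ the \emph{color} of $D_c$.
\end{Definition}

Colors alternate along strands. They are fixed on infinite strands and free on loops. So a valid $\gamma$ has either no states or $2^{\ell(\gamma)}$ states. An admissible $\gamma$ has states: the projective variety $Q_\gamma$ has a $(\C^*)^3$-fixed point $N$, and we apply the construction above to $N$ in place of $\cA$.

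Let $\cO=\C[[\eps^{1/4}]]$. Let $V^{(n)}$ be the vector space over its fraction field with basis the states whose weight is supported in $\Omega_n$. For $v\in\Omega_n$, the point $p=v+c\eps$ is \emph{addable} to $D$ if $D_c$ contains the three incoming edges at $v$. Replacing them by the outgoing edges gives a state $D+p$ of weight $\gamma+\delta_v$. We then call $p$ \emph{removable} from $D+p$.

Split the six edges at each vertex $u$ into $B'(u)=\{a_1,a_2,b_3\}$ and $B''(u)=\{b_1,b_2,a_3\}$, and write $D_c(B)=\sum_{a\in B}D_c(a)$. Define
\begin{align*}
\eta_D(z)&=\prod_{u\in\Omega_{n+1}}\prod_{c=\pm1}(z-u-c\eps)^{1-D_c(B'(u))},\\
\theta_D(z)&=P_n(z)\prod_{u\in\Omega_{n+1}}\prod_{c=\pm1}(z-u-c\eps)^{1-D_c(B''(u))},
\end{align*}
where $P_n(z)=\prod_{u\in\Omega_{n+1}\setminus\Omega_n}\bigl((z-u)^2-\eps^2\bigr)$. By Lemma~\ref{lem:weights}, $\psi_D=\eta_D\theta_D$ has degree $r_n=1+\deg P_n$.

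\begin{Proposition}\label{prop:generic}
The following formulas make $V^{(n)}$ a $\widetilde Y_{r_n}$-module:
\begin{align*}
\psi(z)D&=\psi_D(z)D,\\
e(g)D&=\sum_{p\ \mathrm{addable}}g(p)\,\bigl(\Res_p\eta_D\bigr)\,(D+p),\\
f(g)D&=(h_1h_2)^{-2}\sum_{p\ \mathrm{removable}}g(p)\,\bigl(\Res_p\theta_D\bigr)\,(D-p).
\end{align*}
\end{Proposition}

\begin{proof}
Put $\zeta(z)=\dfrac{(z-h_1)(z-h_2)}{z(z+h_3)}$. Comparing exponents at $v$ and its neighbors gives
\begin{equation}\label{eq:zeta}
\eta_{D+p}(z)=\eta_D(z)/\zeta(z-p),\qquad \theta_{D+p}(z)=\theta_D(z)\,\zeta(p-z).
\end{equation}
Since $\zeta(-z)/\zeta(z)=\varphi(z)$, relation \eqref{eq:R1} follows.

For \eqref{eq:R2}, first consider adding $p$ and removing $p'\ne p$. In one color, two adjacent vertices cannot both be addable or both be removable. So if $p,p'$ have the same color and adjacent vertices, neither order of the two moves is possible. In all other cases the moves are independent, and $\zeta(p-p')$ is finite and nonzero. By \eqref{eq:zeta}, both orders then have the coefficient
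\[
(h_1h_2)^{-2}g(p)g'(p')\,\zeta(p-p')\Res_p\eta_D\,\Res_{p'}\theta_D .
\]
Thus $[e(g),f(g')]$ is diagonal.

A $1$-cover has at most three edges at a vertex, with equality only if they are all incoming or all outgoing. The factor $P_n$ cancels the poles over $\Omega_{n+1}\setminus\Omega_n$. So the poles of $\psi_D$ are simple, and they are exactly the addable and removable points. If $p$ is addable, $\theta_D$ is regular and nonzero at $p$. Using \eqref{eq:zeta} and $\varphi(0)=-1$ we get
\[
\Res_p\eta_D\,\Res_p\theta_{D+p}=-\frac{h_1h_2}{h_3}\Res_p\psi_D=\frac{h_1h_2}{h_3}\Res_p\psi_{D+p}.
\]
Hence $[e(g),f(g')]$ acts on $D$ by $(h_1h_2h_3)^{-1}$ times the sum of the finite residues of $gg'\psi_D$. This is \eqref{eq:R2}.
\end{proof}

\subsection{The modules $W^{(n)}$}

We now choose an $\cO$-form of $V^{(n)}$ in which $\eps$ can be set to zero. Let $\gamma$ have states. For a single edge $a$, let $x_a$ be the function on these states with value $c\eps$ when $a$ has color $c$. These functions generate a local $\cO$-algebra
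\[
R_\gamma\cong\cO[x_1,\dots,x_{\ell(\gamma)}]/(x_i^2-\eps^2).
\]
If $\gamma$ is admissible, Corollary~\ref{cor:cohomology} identifies $R_\gamma/\eps^{1/4}R_\gamma$ with $H^*(Q_\gamma)$, matching the two meanings of $x_a$. The factor of $\eta_D$ at a vertex $u$ equals
\begin{equation}\label{eq:local}
\bigl((z-u)^2-\eps^2\bigr)^{1-\#\{a\in B'(u)\,\mid\, m_\gamma(a)=2\}}\prod_{a\in B'(u)\ \mathrm{single}}(z-u-x_a)^{-1},
\end{equation}
and likewise for $\theta_D/P_n$ with $B''(u)$. In particular the coefficients of $\psi(z)$ act by elements of $R_\gamma$.

Let $\tau(a)=1$ for edges of directions $1,2$ and $\tau(a)=-1$ for edges of direction $3$. For a loop $L$ put
\[
\pi(L)=\frac12+\frac14\sum_{a\in L}\tau(a).
\]
This is an integer. Indeed, suppose that $L$ encloses $n_2$ hexagons and $n_0$ honeycomb vertices. By Euler's formula its length is $4n_2-2n_0+2$, and $n_0$ is even because $D_+$ matches the enclosed vertices. Also $L$ has an even number of edges of direction $3$, since it crosses each lattice line of that direction an even number of times.

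Choose an edge $a$ on every loop $L$ and put $x_L=x_a$. Define
\begin{gather*}
\mu(\gamma)=\frac{\ell(\gamma)}2+\frac14\sum_a\tau(a)\bigl(o_\gamma(a)-o_0(a)\bigr),\qquad
G=\eps^{\mu(\gamma)}\prod_L(x_L/\eps)^{\pi(L)},\\
[F]=\sum_{D\text{ of weight }\gamma}\frac{F(D)}{G(D)}\,D\in V^{(n)}\qquad(F\in R_\gamma).
\end{gather*}

Let $\gamma$ and $\gamma'=\gamma+\delta_v$ be supported in $\Omega_n$ and have states. Write $e_v(g)$ and $f_v(g)$ for the components of $e(g)$ and $f(g)$ between these two weights. Orient each strand so that its edges of color $+$ run from one fixed color class of the bipartite honeycomb to the other. Since $v$ lies on one side of an active strand, all the arcs which that strand shares with the hexagon go around $v$ in the same sense. So all its incoming edges at $v$ have one color, and all its outgoing edges have the other.

Let $y_1,\dots,y_s$ be the functions $x_a$ for the incoming edges at $v$ on the active strands of $m_\gamma$. Let $y'_1,\dots,y'_{s'}$ be those for the outgoing edges on the active strands of $m_{\gamma'}$. If $\beta=1$, we number the infinite strand first.

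\begin{Proposition}\label{prop:pieri}
For $F\in R_\gamma$ we have $e_v(g)[F]=[F']$ with $F'\in R_{\gamma'}$. More precisely, let $U$ be the product of the factors \eqref{eq:local} over $u\in\Omega_{n+1}\setminus\{v\}$, evaluated at $z=v+\xi$. It is a power series in $\eps$, $\xi$ and the $x_a$ with nonzero constant term. Put $H=g(v+\xi)UF$. Up to a nonzero complex factor independent of $n$, $g$ and $F$, the following hold.
\begin{enumerate}
\item If the move creates a hexagonal loop, then $F'=H|_{\xi=y'_1}$.
\item If it deletes a hexagonal loop, then $F'$ is the coefficient of $y_1$ in $H|_{\xi=y_1}$.
\item If $k\ge1$ and $\beta\le1$, then
\[
F'=\prod_{i=2}^{s'}(y'_1+y'_i)\cdot H\big|_{\xi=y_1=\dots=y_s=y'_1}.
\]
\item If $\beta\ge2$, then $F'\in\eps^{1/2}R_{\gamma'}$.
\end{enumerate}
The same statements hold for $f_v(g)$, with primed and unprimed data exchanged and with $U$ formed from $\theta$ in place of $\eta$.
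\end{Proposition}

\begin{proof}
Put $\xi=c\eps$. The point $p=v+\xi$ is addable to $D$ exactly when all $y_i(D)=\xi$. It is removable from $D'$ exactly when all $y'_i(D')=\xi$. Suppose $D'=D+p$. By \eqref{eq:k}, the other color $D_{-c}$ takes the value $1-o_\gamma(a_i)$ on $a_i$ and $o_\gamma(b_i)$ on $b_i$. Therefore
\[
\Res_p\eta_D=(2\xi)^jU,\qquad j=o_\gamma(a_1)+o_\gamma(a_2)-o_\gamma(b_3)-1.
\]
On the six sides of the hexagon $o_{\gamma'}=1-o_\gamma$. Substituting this in the definition of $\mu$ gives
\begin{equation}\label{eq:exponent}
j+\mu(\gamma')-\mu(\gamma)=d,\qquad\text{where }d=\frac{k-1+\alpha'-\alpha}{2}.
\end{equation}

Inactive loops cancel in $G(D')/G(D)$. On an active loop $x_L=\pm\xi$, with a sign that does not depend on $D$. If $\beta=0$, then $\mu(\gamma')-\mu(\gamma)$ is the sum of $\pi(L)$ over the new active loops minus the sum over the old ones. In that case $\xi^jG(D')/G(D)=\pm\xi^d$. If $\beta\ge1$, an infinite strand fixes $c$, and $\xi^jG(D')/G(D)=\pm\eps^d$. In both cases the sign is independent of $D$. So, up to a constant,
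\begin{equation}\label{eq:sum}
F'(D')=\sum_{D+p=D'}\xi^d\,H(D,\xi),
\end{equation}
where $\xi^d$ is read as $\eps^d$ if $\beta\ge1$.

In case (1), $d=0$ and the sum has one term, with $\xi=y'_1$. In case (2), $d=-1$ and the sum runs over $\xi=y_1=\pm\eps$. It gives twice the coefficient of $y_1$.

In case (3), Lemma~\ref{lem:move}(a) gives $d=s'-1$. The sum has one term if all the $y'_i(D')$ are equal, and none otherwise. Accordingly $\prod_{i\ge2}(y'_1+y'_i)$ equals $(2\xi)^{s'-1}$ or $0$, which proves the formula. When $\beta=1$ the substitution is legitimate: we can color the active loops so that all $y_i$ equal the constant $y_1$, and adding $p$ then shows that the constant $y'_1$ equals $y_1$.

In case (4), either $F'=0$, or the sum has one term exactly when $y'_i=\xi$ on all $\alpha'$ new loops, with $\xi=\pm\eps$ fixed. The indicator function of this condition is $\prod(\xi+y'_i)/(2\xi)^{\alpha'}$, the product being over these loops. By Lemma~\ref{lem:move}(b), $d-\alpha'=(k-1-\alpha-\alpha')/2\ge1/2$.

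For $f_v(g)$, the power of $2\xi$ in $\Res_p\theta_{D'}$ is
$o_\gamma(a_3)-o_\gamma(b_1)-o_\gamma(b_2)=k-1-j$, and the ratio of the factors $G$ is inverted. By \eqref{eq:exponent} the total exponent is $(k-1+\alpha-\alpha')/2$. The rest of the argument is symmetric.
\end{proof}

Thus the $\cO$-span of the vectors $[F]$ is stable under $\widetilde Y_{r_n}$. Reduce it modulo $\eps^{1/4}$. The moves with $\beta\ge2$ now act by zero, and the others preserve admissibility by Lemma~\ref{lem:move}(c). So the admissible weights span a submodule. From now on $\eps=0$, also in $P_n$.

\begin{Definition}
Let $W^{(n)}$ be this finite-dimensional $\widetilde Y_{r_n}$-module:
\[
W^{(n)}=\bigoplus_{\supp\gamma\subset\Omega_n}H^*(Q_\gamma).
\]
We denote its operators by $e^{(n)}$, $f^{(n)}$ and $\psi^{(n)}$.
\end{Definition}

Let $\gamma$ be admissible and supported in $\Omega_n$. Every edge at a vertex outside $\Omega_{n+1}$ has $m_\gamma=m_0$. If such an edge is single, it has $x_a=0$ by Corollary~\ref{cor:cohomology}. Hence $\psi^{(n)}(z)$ acts on $H^*(Q_\gamma)$ as multiplication by $P_n(z)\Psi_\gamma(z)$, where
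\begin{equation}\label{eq:Psi}
\Psi_\gamma(z)=\prod_{u\in\Gamma}\Bigl((z-u)^{4-\deg_\gamma(u)}\prod_{a\text{ single at }u}\Bigl(1+\frac{x_a}{z-u}\Bigr)\Bigr).
\end{equation}
Since $\xi^2=0$ in Proposition~\ref{prop:pieri}, the operators $e^{(n)}(g)$ and $f^{(n)}(g)$ depend only on the values and first derivatives of $g$ on $\Omega_n$. They therefore make sense for rational functions $g$ which are regular on $\Omega_n$.

\subsection{Connecting maps and the limit}

\begin{Proposition}\label{prop:connecting}
There is a linear map $\Phi_n\colon W^{(n+1)}\to W^{(n)}$ which is multiplication by a unit on $H^*(Q_\gamma)$ if $\supp\gamma\subset\Omega_n$, and is zero on the other summands. On the summands of the first kind it satisfies
\begin{gather*}
\Phi_n\,e^{(n+1)}(g)=e^{(n)}(g)\,\Phi_n,\qquad
\Phi_n\,f^{(n+1)}(g/P_{n+1})=f^{(n)}(g/P_n)\,\Phi_n,\\
\Phi_n\,\psi^{(n+1)}(z)/P_{n+1}(z)=\bigl(\psi^{(n)}(z)/P_n(z)\bigr)\,\Phi_n .
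\end{gather*}
\end{Proposition}

\begin{proof}
Let $\gamma$ be admissible and supported in $\Omega_n$. Enlarging the window multiplies $\eta$ by the factors \eqref{eq:local} for $u\in\Omega_{n+2}\setminus\Omega_{n+1}$. By the discussion before \eqref{eq:Psi}, their product is a scalar function $\rho(z)$ independent of $\gamma$. It has no zero or pole in $\Omega_n$. Since $\deg_0(u)=4$ for these $u$, the function $\theta/P$ is multiplied by $\rho^{-1}$. By Proposition~\ref{prop:pieri}, for $v\in\Omega_n$ we have
\[
e_v^{(n+1)}(g)=e_v^{(n)}(g\rho),\qquad f_v^{(n+1)}(g/P_{n+1})=f_v^{(n)}\bigl(g/(\rho P_n)\bigr)
\]
on $H^*(Q_\gamma)$. Choose a polynomial $g_0$ such that $\exp g_0$ agrees with $\rho^{-1}$ to first order at each point of $\Omega_n$. Let $\Phi_n$ be the projection onto $W^{(n)}$ followed by $\exp p(g_0)$, with $p$ as in Lemma~\ref{lem:yangian}(a). Conjugation by $\exp p(g_0)$ sends $e^{(n)}(g)$ to $e^{(n)}(g/\rho)$ and $f^{(n)}(g)$ to $f^{(n)}(g\rho)$. This gives the first two relations, and \eqref{eq:Psi} gives the third.
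\end{proof}

\begin{Definition}
Grade $W^{(n)}$ by $|\gamma|$. Let $\widetilde W_\lambda$ be the inverse limit of the $W^{(n)}$ along the $\Phi_n$, taken degree by degree.
\end{Definition}

In each degree, $\Phi_n$ is an isomorphism for large $n$. So $\widetilde W_\lambda=\bigoplus_\gamma W_\gamma$, where projection to $W^{(n)}$ identifies $W_\gamma$ with $H^*(Q_\gamma)$ for all large $n$.

\begin{Theorem}\label{thm:limit}
The operators
\[
e(g)=\lim_ne^{(n)}(g),\qquad f(g)=\lim_nf^{(n)}(g/P_n),\qquad \psi(z)=\lim_n\psi^{(n)}(z)/P_n(z)
\]
make $\widetilde W_\lambda$ a $\widetilde Y_1$-module. The series $\psi(z)$ acts on $W_\gamma$ by $\Psi_\gamma(z)$. The space $W_\gamma$ is its generalized eigenspace with eigenvalue $\psi_\lambda(z)\prod_v\varphi(z-v)^{\gamma(v)}$.
\end{Theorem}

\begin{proof}
By Proposition~\ref{prop:connecting}, the three sequences of operators stabilize in each degree. Relation \eqref{eq:R1} holds because it holds on $W^{(n)}$. To check \eqref{eq:R2} on $W_\gamma$, take $n$ so large that all admissible weights of degree at most $|\gamma|+1$ are supported in $\Omega_{n-1}$. Then all poles of $\Psi_\gamma$ lie in $\Omega_n$. Choose a polynomial $g''$ which agrees with $g'/P_n$ to high order on $\Omega_n$. Then $[e(g),f(g')]$ acts by
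\[
\frac1{h_1h_2h_3}\sum_{v\in\Omega_n}\Res_v\,gg''P_n\Psi_\gamma=\frac1{h_1h_2h_3}\sum_{v\in\Omega_n}\Res_v\,gg'\Psi_\gamma ,
\]
as required. The last statement follows from \eqref{eq:Psi} and Lemma~\ref{lem:weights}.
\end{proof}

\section{Pieri rule and simplicity}\label{sec:pieri}

\subsection{Pieri rule}

Stability carries Proposition~\ref{prop:pieri} over to the limit.

\begin{Corollary}[Pieri rule]\label{cor:pieri}
Let $\gamma$ and $\gamma'=\gamma+\delta_v$ be admissible. Identify $W_\gamma$ and $W_{\gamma'}$ with cohomology rings using one large $n$. Then $e_v(g)\colon W_\gamma\to W_{\gamma'}$ and $f_v(g)\colon W_{\gamma'}\to W_\gamma$ are given by Proposition~\ref{prop:pieri} at $\eps=0$, with $g/P_n$ in place of $g$ in the case of $f_v$.
\end{Corollary}

Apart from the factor $g(v+\xi)U$, cases (1) and (2) are the unit and trace of $\C[x]/(x^2)$. Case (3) is iterated multiplication followed by iterated comultiplication, with $x=0$ on an infinite strand. This proves Theorem~\ref{thm:C}.

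\begin{Example}
Let each $\lambda^i$ be a single box. Then $I=(X_1X_2,X_2X_3,X_3X_1)$ and $\psi_\lambda(z)=z^{-2}\prod_i(z-h_i)$. The only locus of degree one is $Q_{\delta_0}=\PP^1$. On its cohomology $\C[y]/(y^2)$, the series $\psi(z)$ acts by $\psi_\lambda(z)\varphi(z-y)$. The eigenvalue $z^{-2}\prod_i(z+h_i)$ has no pole at $h_i$, yet a box can be added there. That move merges the loop with an infinite strand. Up to units, $e_{h_i}(1)$ sets $y=0$ and $f_{h_i}(1)$ sends $1$ to $y$. In degree two there are four points, $Q_{2\delta_0}$ and the three $Q_{\delta_0+\delta_{h_i}}$.
\end{Example}

\subsection{Nonvanishing and simplicity}

A move which splits a strand does not give a surjective map. The next lemma shows that each weight can be reached without such a move.

\begin{Lemma}\label{lem:good}
Let $\gamma'\ne0$ be admissible. There is a vertex $v$ such that $\gamma=\gamma'-\delta_v$ is admissible and at most one strand of $m_{\gamma'}$ is active at $v$.
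\end{Lemma}

\begin{proof}
The ends of the infinite strands of $m_{\gamma'}$ are those of $m_0$. Since $\gamma'$ is admissible, the two ends of a strand have the same type. By Lemma~\ref{lem:ground}, $m_{\gamma'}$ has exactly one infinite strand of each type. Hence distinct infinite regions bordering a common region have distinct classes.

In the construction of Theorem~\ref{thm:tower}, each finite region has a projective line of possible classes. We may therefore choose $N\in Q_{\gamma'}$ such that, for every region, the regions bordering it have pairwise distinct classes.

The module $\cA/N$ is nonzero, finite-dimensional and $\Gamma$-graded. So it has a one-dimensional submodule in some degree $v$. Its preimage $N^+\subset\cA$ is a point of $Q_\gamma$, so $\gamma$ is admissible. Let $u$ be joined to $v$ by a single edge of $m_{\gamma'}$. This edge is not single for $m_\gamma$, so $N_u=N^+_u$ has the class of $N^+_v$ by \eqref{eq:edge}. By the choice of $N$, all such $u$ lie in one region. Two regions share at most one strand, so at most one strand is active.
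\end{proof}

\begin{Proposition}\label{prop:nonvanishing}
For $v$ as in Lemma~\ref{lem:good}, the images of the maps $e_v(g)\colon W_\gamma\to W_{\gamma'}$ span $W_{\gamma'}$. The kernels of the maps $f_v(g)\colon W_{\gamma'}\to W_\gamma$ have zero intersection.
\end{Proposition}

\begin{proof}
We apply Corollary~\ref{cor:pieri}, using that $U$ is a unit.

Suppose that the move creates a hexagonal loop. Then $W_{\gamma'}=W_\gamma[y]/(y^2)$. The images of $e_v(g)$ for $g=1$ and $g=u-v$ span it. For the same two $g$, the maps $f_v(g)$ recover both coefficients of a fixed unit multiple of their argument.

Suppose that the move deletes a hexagonal loop. Then $W_\gamma=W_{\gamma'}[y]/(y^2)$. Up to units, $e_v(1)$ takes the coefficient of $y$ and $f_v(1)$ is the inclusion.

Otherwise $k\ge1$ and $s'=1$, so case (3) applies. Up to a unit, $e_v(1)$ is the substitution $y_i\mapsto y'_1$, which is surjective. Up to a unit of $W_{\gamma'}$, the map $f_v(1)$ is
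\[
F\longmapsto\prod_{i=2}^s(y_1+y_i)\cdot F|_{y'_1=y_1}.
\]
It is injective, because the coefficient of $y_2\cdots y_s$ recovers $F$.
\end{proof}

\begin{Theorem}\label{thm:simple}
The module $\widetilde W_\lambda$ is the simple $Y_1$-module of lowest weight $\psi_\lambda$. The image of the Cartan subalgebra in $\operatorname{End}(W_\gamma)$ is $H^*(Q_\gamma)$.
\end{Theorem}

\begin{proof}
The space $W_0$ is a line, it is killed by the $f_j$, and $\psi(z)$ acts on it by $\psi_\lambda(z)$. By Theorem~\ref{thm:limit}, every submodule is the sum of its intersections with the $W_\gamma$. It is therefore stable under all $e_v(g)$ and $f_v(g)$. By Proposition~\ref{prop:nonvanishing} and induction on degree, every nonzero submodule contains $W_0$, and $W_0$ generates $\widetilde W_\lambda$. So $\widetilde W_\lambda$ is simple, and Lemma~\ref{lem:yangian}(b) gives the first claim.

By \eqref{eq:Psi}, the Cartan subalgebra acts on $W_\gamma$ through $H^*(Q_\gamma)$. The nilpotent part of $\log\Psi_\gamma(z)$ is $\sum_u\sigma(u)/(z-u)$, where $\sigma(u)$ is the sum of the $x_a$ over the single edges at $u$. So the image contains every $\sigma(u)$.

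Put $\chi(u)=c_1(\cA_u/N_u)$. For each edge $a\colon u\to u'$ we have $c_1(C_a)=\chi(u)-\chi(u')$, and this class vanishes unless $a$ is single. Hence
\[
\sigma(u)=\sum_i\bigl(\chi(u-h_i)-\chi(u+h_i)\bigr).
\]
This is the injective operator of \eqref{eq:difference}. So a linear form on $H^2(Q_\gamma)$ which kills all $\sigma(u)$ kills all $\chi(u)$, and therefore all $x_a$. Thus the $\sigma(u)$ span $H^2(Q_\gamma)$, which generates $H^*(Q_\gamma)$.
\end{proof}

The last assertion of Theorem~\ref{thm:A} can be made explicit as follows.

\begin{Corollary}
The series
\[
\sum_\gamma q^{|\gamma|}\dim W_\gamma=\sum_{\gamma\ \mathrm{admissible}}2^{\ell(\gamma)}q^{|\gamma|}
\]
is the Pandharipande--Thomas box count with legs $\lambda$, normalized to have constant term $1$. It equals
\[
\prod_{j\ge1}(1-q^j)^j\sum_{J}q^{\dim I/J},
\]
where $J$ runs over the monomial ideals of finite colength in $I$.
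\end{Corollary}

\begin{proof}
By Corollary~\ref{cor:cohomology}, $\dim W_\gamma$ is the Euler characteristic of $Q_\gamma$. This equals the Euler characteristic of its $(\C^*)^3$-fixed locus. The generating function of the latter numbers is the box count of \cite{PT}. The second formula is the theorem of Jenne, Webb and Young \cite{JWY}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} Bechtloff Weising M., Murnaghan-type representations for the positive elliptic Hall algebra, \emph{SIGMA} \textbf{22} (2026), 076, arXiv:2405.00756.

\bibitem{COZZ} Cao Y., Okounkov A., Zhou Y., Zhou Z., Shifted quantum groups via critical stable envelopes, arXiv:2601.01518.

\bibitem{CK} Cautis S., Kamnitzer J., Knot homology via derived categories of coherent sheaves.~I. The $\mathfrak{sl}(2)$-case, \emph{Duke Math. J.} \textbf{142} (2008), 511--588.

\bibitem{DKK} Dinkins H., Karpov I., Krylov V., The quantum Hikita conjecture via quasimaps, arXiv:2608.16746.

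\bibitem{FJMM} Feigin B., Jimbo M., Miwa T., Mukhin E., Quantum toroidal $\mathfrak{gl}_1$-algebra: plane partitions, \emph{Kyoto J. Math.} \textbf{52} (2012), 621--659.

\bibitem{FKK} Fontaine B., Kamnitzer J., Kuperberg G., Buildings, spiders, and geometric Satake, \emph{Compos. Math.} \textbf{149} (2013), 1871--1912.

\bibitem{GR} Gaiotto D., Rap\v{c}\'ak M., Miura operators, degenerate fields and the M2-M5 intersection, \emph{J.~High Energy Phys.} \textbf{2022} (2022), no.~1, 086, arXiv:2012.04118.

\bibitem{GKY} Gholampour A., Kool M., Young B., Rank 2 sheaves on toric 3-folds: classical and virtual counts, \emph{Int. Math. Res. Not.} \textbf{2018} (2018), 2981--3069.

\bibitem{JWY} Jenne H., Webb G., Young B., Double-dimer condensation and the PT-DT correspondence, arXiv:2109.11773.

\bibitem{JKNNZ} Jiang J., Kimura T., Nawata S., Noshita G., Zheng J., Three-dimensional spiked quiver theory and the tetrahedron Pandharipande--Thomas vertex, arXiv:2611.36360.

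\bibitem{KW} Kenyon R.W., Wilson D.B., Combinatorics of tripartite boundary connections for trees and dimers, \emph{Electron. J. Combin.} \textbf{16} (2009), R112.

\bibitem{Kh} Khovanov M., A categorification of the Jones polynomial, \emph{Duke Math. J.} \textbf{101} (2000), 359--426.

\bibitem{KN} Kimura T., Noshita G., Gauge origami and quiver W-algebras IV: Pandharipande--Thomas $qq$-characters, preprint, 2025.

\bibitem{Ne} Negu\c{t} A., Category $\mathcal O$ for quantum loop algebras, preprint, 2025.

\bibitem{PT} Pandharipande R., Thomas R.P., The 3-fold vertex via stable pairs, \emph{Geom. Topol.} \textbf{13} (2009), 1835--1876.

\bibitem{Pr} Proch\'azka T., $\mathcal W$-symmetry, topological vertex and affine Yangian, \emph{J.~High Energy Phys.} \textbf{2016} (2016), no.~10, 077, arXiv:1512.07178.

\bibitem{RSYZ} Rap\v{c}\'ak M., Soibelman Y., Yang Y., Zhao G., Cohomological Hall algebras and perverse coherent sheaves on toric Calabi--Yau 3-folds, \emph{Commun. Number Theory Phys.} \textbf{17} (2023), 847--939.

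\bibitem{Se} Serre J.-P., \emph{Trees}, Springer, Berlin, 1980.

\bibitem{Ts} Tsymbaliuk A., The affine Yangian of $\mathfrak{gl}_1$ revisited, \emph{Adv. Math.} \textbf{304} (2017), 583--645.

\end{thebibliography}

\end{document}
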